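\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{teo}{Theorem}
\newtheorem{defi}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Act}{\mathrm{Act}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\epsilon}

\title{Non-classifiability of volume preserving actions of $\SL(n,\ZZ)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{MSC-2020 Classification: 37C85; 22F05; 03E15}

\begin{document}

\begin{abstract}
Let $n\geq 3$. We prove that the smooth ergodic volume preserving actions of
$\SL(n,\ZZ)$ on a fixed closed manifold of dimension $2n+1$ cannot be classified
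by countable structures up to topological conjugacy. Without ergodicity,
conjugacy is not even a Borel relation, already in dimension $n+1$. This answers
in the negative the global form of Zimmer's classification problem. We also
obtain ergodic actions with infinite dimensional spaces of volume preserving
deformations, and deformations which change the topological entropy. All the
examples are blow-ups of algebraic actions, twisted along the exceptional divisor.
\end{abstract}
\maketitle

\section{Introduction}
Two actions $\alpha$ and $\tilde\alpha$ of a group $\Gamma$ on a closed manifold
$M$ are \emph{topologically conjugate} if some homeomorphism $H$ of $M$ satisfies
$H\alpha(\gamma)=\tilde\alpha(\gamma)H$ for all $\gamma\in\Gamma$. For
$\Gamma=\ZZ$ it is a theorem that smooth actions admit no reasonable
classification. This is due to Foreman and Gorodetski \cite{FG} for topological
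conjugacy, and to Foreman and Weiss \cite{FW} for measurable isomorphism.

Lattices in simple Lie groups of higher rank are far more rigid, and Zimmer
\cite{Z} proposed to classify their ergodic volume preserving actions. The
hypothesis on the volume excludes the examples of Stuck \cite{St}, which are
induced from arbitrary flows and have no invariant probability measure. In low
dimension the program succeeds. Volume preserving actions of $\SL(n,\ZZ)$,
$n\geq 3$, are finite in dimension less than $n$, by Brown, Fisher and Hurtado
\cite{BFH}, and Fisher and Melnick \cite{FM} have conjectured a complete list in
dimension $n$.

Not every action is algebraic. Katok and Lewis \cite{KL} found others by blowing
up fixed points. Benveniste \cite{Be}, and later Fisher \cite{F1}, obtained finite
dimensional families of them by blowing up submanifolds. These examples have been
taken as evidence that no clean classification should be expected (see
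\cite{F2}), but we know of no theorem that rules one out. We prove two such
theorems.

From now on $\Gamma=\SL(n,\ZZ)$, with $n\geq 3$. A \emph{volume} is a probability
measure with positive $C^\infty$ density; manifolds need not be orientable. We
write $\Act(M,m)$ for the Polish space of $C^\infty$ actions of $\Gamma$ on $M$
preserving the volume $m$. An equivalence relation is \emph{classifiable by
countable structures} if one can assign to each point, in a Borel way, a countable
structure (a graph, a group, an order, etc.), so that two points are equivalent
exactly when their structures are isomorphic. Classification by a sequence of
real invariants is a special case. Our main result is the following.

\begin{teo}\label{erg}
There is a closed manifold $M$ of dimension $2n+1$, with a volume $m$, such that
topological conjugacy of ergodic actions in $\Act(M,m)$ is not classifiable by
countable structures. More precisely, there is a continuous map from $\RR^\NN$ to
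the ergodic actions in $\Act(M,m)$ such that the images of $x$ and $y$ are
topologically conjugate if and only if $x_j-y_j\to 0$.
\end{teo}

The first assertion follows from the second. Indeed, by Hjorth's theory of
turbulence \cite[Chapter 3]{Hj}, the relation $x_j-y_j\to 0$ on $\RR^\NN$ is not
classifiable by countable structures.

If ergodicity is dropped, classification fails in the first dimension beyond the
conjecture of Fisher and Melnick.

\begin{teo}\label{nonborel}
There is a closed manifold $M$ of dimension $n+1$, with a volume $m$, such that
the set of topologically conjugate pairs is a complete analytic subset of
$\Act(M,m)^2$. In particular it is not a Borel set.
\end{teo}

A conjecture stated in several forms by Labourie, Margulis and Zimmer predicts
that actions of this kind are algebraic on an open dense set (see \cite{F2}). Our
examples agree with it: within each family they are all smoothly conjugate, off a
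hypersurface, to one algebraic action. So that conjecture cannot be upgraded to a
classification on the whole manifold. Theorems \ref{erg} and \ref{nonborel} make
no claim about the complexity of smooth conjugacy.

\subsection{Deformations and entropy}
The same construction gives infinite dimensional moduli. Write $\TT=\RR/\ZZ$.

\begin{teo}\label{moduli}
Let $(M,m)$ be as in Theorem \ref{erg}. There is a continuous family of ergodic
actions in $\Act(M,m)$, indexed by the functions $Y\in C^\infty(\TT)$ with $Y>0$
and $Y'>-1$, in which two actions are topologically conjugate if and only if the
two functions differ by a rotation of $\TT$. If $Y$ is real analytic, so are the
action and the volume, for a compatible analytic structure on $M$.
\end{teo}

Zimmer's cocycle superrigidity constrains the entropy with respect to the volume
\cite{Z}. It turns out that the topological entropy is not constrained.

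\begin{teo}\label{entropy}
On some closed manifold of dimension $6n+3$ there is a smooth path $\alpha_s$,
$s\geq 0$, of ergodic actions of $\Gamma$ preserving the same volume, all
measurably isomorphic, such that:
\begin{enumerate}
\item if $\gamma\neq I$ is symmetric and positive definite, then
$\htop(\alpha_s(\gamma))$ takes every value in
$[\htop(\alpha_0(\gamma)),\infty)$;
\item for all but countably many $s$, some orbit closure of $\alpha_s$ is locally
the product of a disc and a Cantor set.
\end{enumerate}
\end{teo}

\begin{cor}\label{lie}
Let $G$ be a connected non-compact simple Lie group with trivial center. On some
closed manifold there is a smooth path of mixing volume preserving actions of
$G$, all measurably isomorphic, along which the topological entropy of $a\in G$
tends to infinity whenever $\mathrm{Ad}(a)$ has a real eigenvalue larger than one.
\end{cor}

\subsection{About the proofs}
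We blow up a torus $B$ of fixed points of an algebraic action, following
\cite{KL} and \cite{Be}. Before attaching the exceptional divisor, we move the
points at distance $r$ from $B$ along a flow of $B$, for a time proportional to
$\log r$. The action does not change off the divisor, while on the divisor it
becomes an action of Stuck's type. Similar twisted formulas appear in Uchida
\cite{U}, Cairns and Ghys \cite{CG} and Fisher and Melnick \cite{FM}. In Section
\ref{twist} we show that the twist is compatible with an invariant volume. Theorem
\ref{nonborel} then follows, in Section \ref{low}, by reading the flow on the
divisor.

For ergodic actions we take as $B$ the center of a Heisenberg nilmanifold. Now a
conjugacy must be affine off the divisor. It extends across the divisor exactly
when the two flows are asymptotic to each other, in the sense of Proposition
\ref{wave}. In Section \ref{ergodic} we encode the relation $x_j-y_j\to0$ in this
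condition.

\section{Twisted blow-ups}\label{twist}

\subsection{Two algebraic actions}
The first action is on $\TT^n\times\TT$, given by $\gamma(v,b)=(\gamma v,b)$.

For the second one, consider the Heisenberg group $\RR^n\times\RR^n\times\RR$,
with product
\[(x,y,z)(x',y',z')=(x+x',\,y+y',\,z+z'+x\cdot y'),\]
and let $N_1$ be its quotient, on the right, by the lattice $\ZZ^{2n+1}$. The
automorphisms
\[\gamma(x,y,z)=(\gamma x,\gamma^{-T}y,z)\]
give an action of $\Gamma$ on $N_1$ which preserves Haar measure. The projection
$\pi:N_1\to\TT^{2n}$ is a principal circle bundle, and the circle action
$z\mapsto z+\theta$ commutes with $\Gamma$.

The group $\Gamma$ contains matrices with no eigenvalue of modulus one. An
automorphism of a nilmanifold is ergodic as soon as it is ergodic on the maximal
torus factor \cite{P}. Hence the diagonal action on $N_1^k$ is ergodic for every
$k\geq1$.

Let $N$ be either $\TT^n\times\TT$ or $N_1^k$. Let $B\subset N$ be the torus
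$\{0\}\times\TT$ or $\pi^{-1}(0)^k$, and let $V$ be the representation $\RR^n$ or
$(\RR^n\oplus\RR^{n*})^k$, respectively. Put $d=\dim V$. A tube around $B$ has
coordinates $(v,b)$, with $v\in V$, $|v|<\eps$ and $b\in B$. The volume is
$dv\,db$, and each $\gamma$ acts near $B$ by $(v,b)\mapsto(\gamma v,b)$.

On the tube minus $B$ we use the coordinates
\[\omega=v/|v|,\qquad t=\log 3+d\log(|v|/\eps)\in(-\infty,\log 3).\]
The volume becomes a constant multiple of $e^t\,d\omega\,dt\,db$. For $t$ close to
$-\infty$ we have
\begin{equation}\label{polar}
\gamma(\omega,t,b)=(\gamma\cdot\omega,\ t+c(\gamma,\omega),\ b),
\qquad \gamma\cdot\omega=\frac{\gamma\omega}{|\gamma\omega|},
\quad c(\gamma,\omega)=d\log|\gamma\omega|.
\end{equation}
The \emph{blow-up} of $N$ along $B$ is the closed manifold $M$ obtained by gluing
\[\big(S^{d-1}\times(-3,3)\times B\big)\big/\,(\omega,u,b)\sim(-\omega,-u,b)\]
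to $N\smallsetminus B$ through $u=e^t$. The volume extends to a volume $m$ on $M$.
The \emph{divisor} is the hypersurface $D=\{u=0\}=\PP(V)\times B$.

\subsection{Local model around the divisor}
\begin{defi}
A smooth vector field $Y$ on $B$ is admissible if the function $g=1+\dv Y$ is
positive. Its associated flow $\varphi^t$ is the flow of $X=Y/g$.
\end{defi}

\begin{prop}\label{construction}
For every admissible $Y$ there are a smooth action $\alpha_Y$ of $\Gamma$ on $M$,
an invariant volume $m_Y$, and a diffeomorphism
$\Psi_Y:N\smallsetminus B\to M\smallsetminus D$ such that:
\begin{enumerate}
\item $\Psi_Y$ conjugates the algebraic action to $\alpha_Y$, and sends the volume
of $N$ to $m_Y$.
\item For $t\leq-1$ we have $\Psi_Y(\omega,t,b)=(\omega,u,\varphi^t(b))$, where
$u=u(t,b)>0$. Moreover $u\to0$ if and only if $t\to-\infty$, uniformly in $b$.
\item On $D$ we have
$\alpha_Y(\gamma)(\omega,b)=(\gamma\cdot\omega,\varphi^{c(\gamma,\omega)}(b))$.
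\item $\alpha_Y$ and $m_Y$ depend continuously on $Y$ in the $C^\infty$ topology,
and smoothly on parameters. If $\dv Y=0$, then $m_Y=m$.
\item If $Y$ is real analytic, then $\alpha_Y$ and $m_Y$ are real analytic for a
compatible analytic structure on $M$.
\end{enumerate}
\end{prop}

\begin{proof}
On $\RR\times B$ consider the vector field $\eta=(u\partial_u+Y)/g$ and the density
$\nu=g\,du\,db$. The flow of $\eta$ is
\[\Phi^t(u,b)=\Big(u\exp\int_0^t\frac{ds}{g(\varphi^s b)},\ \varphi^t b\Big).\]
The Euclidean divergence of $g\eta$ is $1+\dv Y=g$. Therefore
$(\Phi^t)^*\nu=e^t\nu$.

Fix a smooth function $\tau$ with $\tau(t)=t$ for $t\leq-1$, $\tau(t)=0$ for
$t\geq1$, and $0\leq\tau'\leq1$. Define
\[W(t,b)=\Phi^{\tau(t)}\big(e^{t-\tau(t)},b\big).\]
If we write $W(t,b)=(u,b')$, then
\[b'=\varphi^{\tau(t)}b,\qquad
\log u=t-\tau(t)+\int_0^{\tau(t)}\frac{ds}{g(\varphi^{-s}b')}.\]
For fixed $b'$, the derivative of $\log u$ with respect to $t$ is
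$1-\tau'+\tau'/g(b)$, which lies between two positive constants. So $W$ is a
diffeomorphism from $\RR\times B$ onto $(0,\infty)\times B$, and $W(t,b)=(e^t,b)$
for $t\geq1$. Let $\Psi_Y$ be $(\omega,t,b)\mapsto(\omega,W(t,b))$ in the tube, and
the identity outside. This gives (2).

For $t\leq-1$ we have $W(t,b)=\Phi^t(1,b)$. The flux of $\eta$ through $\{u=1\}$,
with respect to $\nu$, is $db$. Since $(\Phi^t)^*\nu=e^t\nu$, it follows that
$W^*\nu=e^t\,dt\,db$ for $t\leq-1$. Hence the image of the volume of $N$ is, near
$D$, a constant multiple of $g\,d\omega\,du\,db$. It extends to a volume $m_Y$ on
$M$.

Put $\alpha_Y(\gamma)=\Psi_Y\gamma\Psi_Y^{-1}$ on $M\smallsetminus D$. By
(\ref{polar}), near $D$ this map is
\begin{equation}\label{local}
(\omega,u,b)\longmapsto\big(\gamma\cdot\omega,\ \Phi^{c(\gamma,\omega)}(u,b)\big).
\end{equation}
Formula (\ref{local}) is smooth across $u=0$, and it commutes with the involution
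$(\omega,u,b)\mapsto(-\omega,-u,b)$. So $\alpha_Y(\gamma)$ extends smoothly to $M$.
The group relations and the invariance of $m_Y$ extend by continuity. This proves
(1) and (3).

For each $\gamma$, the neighborhood of $D$ where (\ref{local}) holds can be chosen
locally uniformly in $Y$. So the dependence claimed in (4) follows from that of a
flow on its vector field. If $\dv Y=0$, then $W(t,b)=(e^t,\varphi^{\tau(t)}b)$ and
$\varphi^t$ preserves $db$, so $m_Y=m$.

For (5), use the analytic charts of $N\smallsetminus B$, transported by $\Psi_Y$,
together with the coordinates $(\omega,u,b)$ on a small neighborhood of $D$. The
transition is given by $(t,b)\mapsto\Phi^t(1,b)$, which is analytic, and so are
(\ref{local}) and $g$.
\end{proof}

Moser's construction \cite{Mo} gives a diffeomorphism of $M$ that sends $m_Y$ to
$m$ and depends continuously on $Y$. Conjugating $\alpha_Y$ by it, we obtain a
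continuous map from the admissible vector fields to $\Act(M,m)$. This does not
change conjugacy classes, so we keep working with $\alpha_Y$ itself.

When $B=\TT$ we identify vector fields with functions. The objects attached to a
second admissible field $\tilde Y$ will carry a tilde.

\section{Actions in dimension $n+1$}\label{low}
In this section $N=\TT^n\times\TT$ and $D=\PP^{n-1}\times\TT$.

\begin{lem}\label{readflow}
If a homeomorphism $h$ of $\TT$ satisfies $h\varphi^t=\tilde\varphi^t h$ for all
$t$, then $\alpha_Y$ and $\alpha_{\tilde Y}$ are topologically conjugate.
Conversely, if these actions are topologically conjugate, then so are the maps
$\varphi^s$ and $\tilde\varphi^s$, for some $s>0$.
\end{lem}

\begin{proof}
The map $\mathrm{id}\times h$ commutes with the action on $N$. Near $D$, the
conjugacy $\Psi_{\tilde Y}(\mathrm{id}\times h)\Psi_Y^{-1}$ has the form
$(\omega,u,b)\mapsto(\omega,\tilde u,h(b))$, where $\tilde u\to0$ as $u\to0$. So it
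extends to a homeomorphism of $M$.

For the converse, we first describe $D$ in dynamical terms. Every orbit of
$\Gamma$ in $\TT^n$ is finite or dense. Indeed, if a coordinate $v_i$ is
irrational, elementary matrices show that the orbit closure of $v$ contains all
points with $i$-th coordinate $v_i$, and we can then repeat the argument with
another coordinate. So the orbit closure of any point of $M\smallsetminus D$
contains a finite orbit. There are no finite orbits in $D$, since there are none
in $\PP^{n-1}$. Therefore any conjugacy $H$ preserves $D$.

Let $w\in\ZZ^n\smallsetminus\{0\}$. Its stabilizer in $\Gamma$ contains all the
integer transvections in the direction of $w$, so it fixes no line other than
$[w]$. By Proposition \ref{construction}(3), the fixed set of this stabilizer in
$D$ is $\{[w]\}\times\TT$, for both actions. Thus $H$ preserves these circles, and
by continuity it preserves $\{\omega\}\times\TT$ for every $\omega$.

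Finally, take $\gamma\in\Gamma$ with an eigenvector $\omega$ of eigenvalue
$\lambda>1$. On $\{\omega\}\times\TT$, the map $H$ conjugates $\varphi^s$ to
$\tilde\varphi^s$, with $s=n\log\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nonborel}]
The set of conjugate pairs is analytic, being the projection of a closed subset of
$\Act(M,m)^2\times\mathrm{Homeo}(M)$. By Friedman and Stanley \cite{FS}, the set of
isomorphic pairs of linear orders on $\NN=\{1,2,\dots\}$ is complete analytic. It
is enough to reduce the latter set continuously to the former. We code an order by
intervals, as is done for homeomorphisms of the interval in \cite{Hj}.

Given an order $\prec$, let
\[l_j=2^{-j-1},\qquad a_j=\sum_{i\prec j}l_i,\qquad I_j=(a_j,a_j+l_j).\]
These intervals are disjoint and are arranged according to $\prec$. Their total
length is $1/2$, so their union is dense in $[0,1/2]$. Put $I_0=(1/2,1)$. Let
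$\zeta$ be a smooth function on $\RR$ which is positive on $(0,1)$ and zero
elsewhere, and define
\[Y_\prec(b)=\delta\sum_{j\geq1}e^{-1/l_j}\,\zeta\Big(\frac{b-a_j}{l_j}\Big)
-\delta\,\zeta(2b-1).\]
The series converges in $C^\infty$, uniformly in $\prec$, and each $a_j$ depends
continuously on $\prec$. So $Y_\prec$ depends continuously on $\prec$. If
$\delta>0$ is small, all these fields are admissible. The associated flow moves
forward on $I_j$ for $j\geq1$, moves backward on $I_0$, and fixes all other points.

Suppose that two orders are isomorphic. Map each $I_j$ onto the corresponding
interval, and $I_0$ onto itself, by a conjugacy between the restricted flows. The
result is an increasing bijection between dense subsets of $[0,1]$. It extends to a
homeomorphism of $\TT$ that conjugates the flows. By Lemma \ref{readflow}, the
actions are conjugate.

Suppose now that the actions are conjugate. Then some homeomorphism $h$ conjugates
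$\varphi^s$ to $\tilde\varphi^s$, with $s>0$, and $h$ matches the two collections
of intervals. It cannot reverse orientation, because each flow has infinitely many
forward intervals and only one backward interval. So $h(I_0)=I_0$, and $h$ induces
an isomorphism of the two orders.
\end{proof}

\section{Ergodic actions}\label{ergodic}
From now on $N=N_1^k$, so all the actions $\alpha_Y$ are ergodic. Until
\S\ref{topent} we take $k=1$. Then $\dim M=2n+1$ and $B=\TT$.

\subsection{Conjugacies}
For $\eps_1,\eps_2\in\{1,-1\}$ and $\theta\in\TT$, the map
\begin{equation}\label{affine}
A(x,y,z)=(\eps_1x,\ \eps_2y,\ \eps_1\eps_2z+\theta)
\end{equation}
of $N_1$ commutes with $\Gamma$ and preserves $B$.

\begin{lem}\label{rigid}
If $H$ is a topological conjugacy from $\alpha_Y$ to $\alpha_{\tilde Y}$, then
$H(D)=D$, and $\Psi_{\tilde Y}^{-1}H\Psi_Y$ has the form (\ref{affine}).
\end{lem}

\begin{proof}
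Let $p:M\to\TT^{2n}$ be equal to $\pi\Psi_Y^{-1}$ off $D$, and to $0$ on $D$. This
map is continuous and equivariant, and $p^{-1}(0)=D$. Define $\tilde p$ in the same
way.

We claim that $p$ induces an isomorphism on $H^1(\,\cdot\,;\ZZ)$. This holds for
$\pi$, and also for its restriction to $N_1\smallsetminus B$, since $B$ has
codimension at least three. So it suffices to see that the restriction
$H^1(M;\ZZ)\to H^1(M\smallsetminus D;\ZZ)$ is injective. Let $U$ be the tube around
$D$. The group $\pi_1(U\smallsetminus D)$ has index two in $\pi_1(U)$. Hence a
homomorphism $\pi_1(M)\to\ZZ$ that vanishes on $\pi_1(M\smallsetminus D)$ also
vanishes on $\pi_1(U)$, and it is zero by van Kampen's theorem. The claim follows.

Consequently there is a unique $L\in\mathrm{GL}(2n,\ZZ)$ such that $\tilde pH$ is
homotopic to $Lp$. By uniqueness, $L$ commutes with $\Gamma$. Since $n\geq3$, the
representations $\RR^n$ and $\RR^{n*}$ are absolutely irreducible and not
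isomorphic. Thus $L(x,y)=(\eps_1x,\eps_2y)$, with $\eps_i=\pm1$.

Next we use the argument of Franks \cite{Fr}. The map $\tilde pH-Lp$ is
equivariant and null-homotopic. Let $F:M\to\RR^{2n}$ be a lift of it, and take
$\gamma\in\Gamma$ with no eigenvalue of modulus one. Then
$F\circ\alpha_Y(\gamma)=\gamma F+w$ for some $w\in\ZZ^{2n}$. So the bounded set
$F(M)$ is invariant under a hyperbolic affine map, and it must be a point. Hence
$\tilde pH-Lp$ is constant. Its value is fixed by $\Gamma$, so it is $0$. In
particular $H(D)=D$.

After composing $\Psi_{\tilde Y}^{-1}H\Psi_Y$ with a map of the form
(\ref{affine}), we get a homeomorphism $H_0$ of $N_1\smallsetminus B$ which
commutes with $\Gamma$ and preserves each fiber of $\pi$. Let $q$ be a prime, and
let $x,y\in q^{-1}\ZZ^n$ with $x_2,y_1\notin\ZZ$. The matrix $I+qE_{12}$ sends
$(x,y,z)$ to
\[(x+qx_2e_1,\ y-qy_1e_2,\ z)=(x,\ y,\ z+qx_2y_1)\,(qx_2e_1,\ -qy_1e_2,\ 0),\]
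and the last factor belongs to the lattice. So this matrix acts on the fiber over
$(x,y)$ as a rotation of order $q$. On that fiber, $H_0$ commutes with all
rotations by multiples of $1/q$. As $q\to\infty$, both the fibers and the
rotations become dense. By continuity, $H_0$ commutes with the circle action.

Therefore $H_0$ rotates each fiber, by an angle which is a continuous
$\Gamma$-invariant function on $\TT^{2n}\smallsetminus\{0\}$. By ergodicity this
angle is constant.
\end{proof}

\begin{prop}\label{wave}
The actions $\alpha_Y$ and $\alpha_{\tilde Y}$ are topologically conjugate if and
only if there is an isometry $\sigma$ of $\TT$ such that the maps
\[h_t=\tilde\varphi^{-t}\circ\sigma\circ\varphi^t\]
converge uniformly to a homeomorphism $h$ as $t\to+\infty$. In that case
$h\varphi^s=\tilde\varphi^sh$ for all $s$.
\end{prop}

\begin{proof}
By Lemma \ref{rigid}, the actions are conjugate if and only if
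$\Psi_{\tilde Y}A\Psi_Y^{-1}$ extends to a homeomorphism of $M$, for some $A$ as
in (\ref{affine}). In the tube we have $A(\omega,t,b)=(L\omega,t,\sigma b)$, where
$L$ is orthogonal and $\sigma$ is an isometry of $\TT$. Every isometry occurs in
this way.

Given $t\geq1$ and $b\in\TT$, consider the point
$\Psi_Y(\omega,-t,\varphi^tb)=(\omega,u,b)$. All points of $M\smallsetminus D$
close to $D$ have this form. Its image under $\Psi_{\tilde Y}A\Psi_Y^{-1}$ is
$(L\omega,\tilde u,h_t(b))$. By Proposition \ref{construction}(2), the conditions
$u\to0$, $\tilde u\to0$ and $t\to+\infty$ are equivalent, uniformly in $b$. So a
continuous extension exists exactly when $h_t$ converges uniformly to some map
$h$. On $D$ the extension is $(\omega,b)\mapsto(L\omega,h(b))$, and it is bijective
exactly when $h$ is. The last assertion follows from the identity
$h_t\varphi^s=\tilde\varphi^sh_{t+s}$.
\end{proof}

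\begin{proof}[Proof of Theorem \ref{moduli}]
If $Y$ and $\tilde Y$ differ by a rotation $\sigma$, then $h_t=\sigma$ for all $t$,
and the actions are conjugate.

Conversely, suppose that the actions are conjugate. Since $Y$ and $\tilde Y$ are
positive, both flows are periodic. They are conjugate by $h$, so they have the
same period. Then $t\mapsto h_t$ is periodic and convergent, hence constant. Thus
$\sigma$ sends $X$ to $\tilde X$, and it is a rotation because both fields are
positive.

It remains to see that $X$ determines $Y$. We have $Y=X(1+Y')$. The difference $f$
of two solutions satisfies $f'=f/X$. Since $\int_\TT db/X>0$, the only periodic
solution is $f=0$. The statement on analyticity is Proposition
\ref{construction}(5).
\end{proof}

\subsection{Turbulence}
Now we use flows with a single fixed point. Let
\[Y_*(b)=\delta\exp\Big(-\frac1{b(1-b)}\Big)\quad\text{for }0<b<1,\qquad Y_*(0)=0.\]
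Let $\beta:\RR\to[0,1]$ be smooth, with compact support in $(1/2,1)$ and with
maximum equal to $1$. For $x\in[0,1]^\NN$ put
\[F_x(b)=\sum_{j\geq1}x_j\,\beta\big(2^j(1-b)\big),\qquad
Y_x=\frac{Y_*}{1+Y_*F_x'}.\]
The terms of the sum have disjoint supports, and
$|F_x^{(i)}(b)|\leq C_i(1-b)^{-i}$, with constants independent of $x$. So
$Y_*F'_x$ and all its derivatives tend to zero as $b\to1$, uniformly in $x$. Fix
$\delta>0$ so small that $|Y_*F_x'|\leq1/2$ and $|Y_x'|<1$ for all $x$. Then $Y_x$
is a smooth admissible field on $\TT$, which vanishes at $0$ and is positive
elsewhere. The map $x\mapsto Y_x$ is continuous in the $C^\infty$ topology.

\begin{lem}\label{czero}
For $x,y\in[0,1]^\NN$, the actions $\alpha_{Y_x}$ and $\alpha_{Y_y}$ are
topologically conjugate if and only if $x_j-y_j\to0$.
\end{lem}

\begin{proof}
We apply Proposition \ref{wave} to $Y=Y_x$ and $\tilde Y=Y_y$. First, only
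$\sigma=\mathrm{id}$ can give a homeomorphism in the limit. For any $b$ we have
$\sigma\varphi^t(b)\to\sigma(0)$. If $\sigma(0)\neq0$, this implies $h_t(b)\to0$,
so the limit is constant. If $\sigma(b)=-b$, a limit homeomorphism would reverse
orientation and conjugate two flows that both move forward, which is impossible.

So let $\sigma=\mathrm{id}$. The flow $\varphi^t$ is generated by $Y_x/(1+Y_x')$,
and $1/Y_x=1/Y_*+F_x'$. Hence the function
\[T_x(b)=\int_{1/2}^b\frac{ds}{Y_*(s)}+F_x(b)+\log Y_x(b)\]
is an increasing diffeomorphism from $(0,1)$ onto $\RR$, and
$T_x(\varphi^tb)=T_x(b)+t$. The same holds for $T_y$ and $\tilde\varphi^t$. It
follows that
\begin{equation}\label{delay}
T_y(h_t(b))=T_x(b)+(T_y-T_x)(\varphi^tb),\qquad 0<b<1.
\end{equation}

If $h_t$ converges to a homeomorphism, the limit fixes $0$ and preserves $(0,1)$.
Then (\ref{delay}) shows that $T_y-T_x$ has a finite limit as $b\to1$. Conversely,
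if it has a finite limit $\ell$, then $h_t$ converges pointwise to the
homeomorphism $T_y^{-1}(T_x+\ell)$ of $[0,1]$. The convergence is uniform, because
the maps are monotone.

Finally, $Y_y/Y_x\to1$ as $b\to1$, so $T_y-T_x=F_y-F_x+o(1)$. The function
$F_y-F_x$ vanishes at the points $1-2^{-j}$. Its maximal absolute value between
$1-2^{-j}$ and $1-2^{-j-1}$ is $|x_j-y_j|$. So it has a limit if and only if
$x_j-y_j\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{erg}]
It remains to pass from $\RR^\NN$ to $[0,1]^\NN$, which is standard. Let
$\kappa(s)=\max\{0,\min\{1,s\}\}$, and send $x\in\RR^\NN$ to the array
$\kappa(x_i-j)$, indexed by $(i,j)\in\NN\times\ZZ$. This map is continuous.

The number $|\kappa(x_i-j)-\kappa(y_i-j)|$ is the length of the part of $[j,j+1]$
that lies between $x_i$ and $y_i$. For fixed $i$, it vanishes for all but finitely
many $j$, and its maximum over $j$ lies between $\frac12\min\{1,|x_i-y_i|\}$ and
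$|x_i-y_i|$. So the difference of two arrays tends to zero at infinity if and only
if $x_i-y_i\to0$. Enumerate $\NN\times\ZZ$ and apply Lemma \ref{czero}.
\end{proof}

\subsection{Topological entropy}\label{topent}
Here $k=3$, so that $B=\TT^3$ and $d=6n$. Take a Hamiltonian diffeomorphism of
$\TT^2$ with an invariant set conjugate to the full shift on two symbols, for
instance a power of one with a transverse homoclinic point. Its suspension is a
divergence free vector field $Y$ on $\TT^3$. Let $\varphi^t$ be the flow of $Y$,
and let $K\subset\TT^3$ be the suspension of the shift. Then
$\htop(\varphi^1)>0$, and $\varphi^t|_K$ has a dense orbit for every irrational
$t$.

\begin{proof}[Proof of Theorem \ref{entropy}]
Put $\alpha_s=\alpha_{sY}$. By Proposition \ref{construction}, these actions
preserve $m$ and are measurably isomorphic to the action on $N$.

Let $\gamma\neq I$ be symmetric and positive definite. Let $\chi>0$ be the maximum
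of $|\log\lambda|$ over its eigenvalues $\lambda$ in $V$. An ergodic measure of
$\alpha_s(\gamma)$ is carried either by $M\smallsetminus D$ or by $D$. Those of the
first kind correspond to the ergodic measures of $\gamma$ on $N$, other than the
Dirac masses on $B$. One of the second kind projects to a Dirac mass at an
eigenline, because every orbit of $\gamma$ in $\PP(V)$ converges to an eigenline.
Over an eigenline with eigenvalue $\lambda$, the map is $\varphi^{sd\log\lambda}$.
The variational principle gives
\[\htop(\alpha_s(\gamma))=
\max\big\{\htop(\gamma|_N),\ sd\chi\,\htop(\varphi^1)\big\},\]
and (1) follows.

For (2), let $\PP^{n-1}\subset\PP(V)$ come from the first summand of $V$. The set
$\PP^{n-1}\times K$ is closed and invariant. Let $\omega\in\PP^{n-1}$ be an
eigenline of $\gamma$ with eigenvalue $\lambda>1$. If $sd\log\lambda$ is
irrational, some point has an $\alpha_s(\gamma)$-orbit which is dense in
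$\{\omega\}\times K$. The orbit $\Gamma\omega$ is dense in $\PP^{n-1}$: powers of a
suitable transvection take $\omega$ towards a rational line, and the rational lines
form a single dense orbit. So the orbit closure of our point is
$\PP^{n-1}\times K$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{lie}]
By Borel \cite{Bo}, there is a connected $\QQ$-simple adjoint group $\mathbf G$
such that $\mathbf G(\RR)^0$ is the product of $G$ and a compact group, and
$\mathbf G(\ZZ)$ is cocompact. Let $\Delta$ be a torsion free subgroup of finite
index of $\mathbf G(\ZZ)\cap\mathbf G(\RR)^0$. It embeds as a cocompact lattice in
$G$. The adjoint representation of $\mathbf G$ embeds it in $\SL(n,\ZZ)$, with
$n=\dim\mathbf G\geq3$, and $\RR^n$ contains the Lie algebra $\mathfrak g$ of $G$
as an invariant subspace.

By the Borel density theorem, no non-zero vector of $\RR^n$ or of its dual has a
finite $\Delta$-orbit. So $\Delta$ acts ergodically on $\TT^{6n}$. A countable
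group of automorphisms of a nilmanifold is ergodic if it is ergodic on the maximal
torus factor \cite{BG}. Hence $\alpha_s|_\Delta$ is ergodic.

The induced actions of $G$ on the closed manifolds $(G\times M)/\Delta$ are
therefore ergodic, and they are mixing by the Howe--Moore theorem \cite{HM}. They
preserve a volume and are all measurably isomorphic. These manifolds form a smooth
bundle over the parameter $s$, so by \cite{Mo} we may identify all of them,
together with their volumes.

On $\PP(\mathfrak g)\times\TT^3\subset D$, the formula in Proposition
\ref{construction}(3) defines an action of the whole group $G$. So the induced
action contains $G/\Delta\times\PP(\mathfrak g)\times\TT^3$, with the diagonal
action. Suppose that $\mathrm{Ad}(a)$ has an eigenline $\omega$ with eigenvalue
$\lambda>1$. Then $G/\Delta\times\{\omega\}\times\TT^3$ is invariant under $a$, and
has $\varphi^{sd\log\lambda}$ as a factor. Thus the topological entropy of $a$ is
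at least $sd\log\lambda\cdot\htop(\varphi^1)$.
\end{proof}

\end{document}
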